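\documentclass[reqno,12pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\rr}{\mathbb R}
\newcommand{\ee}{\mathbb E}
\newcommand{\pp}{\mathbb P}
\newcommand{\ff}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\DD}{\mathcal D}
\newcommand{\UU}{\mathcal U}
\newcommand{\LL}{\mathcal L}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bG}{\mathbf G}
\newcommand{\bB}{\mathbf B}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\len}{len}

\numberwithin{equation}{section}

\begin{document}

\title{Dimension-free Mixing for Randomized Hadamard Transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

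\begin{abstract}
We prove that repeated randomized Hadamard transforms approach a uniform
random rotation, in the quadratic Wasserstein distance, at a speed which does
not depend on the dimension. After $C\log^{10}(1/\eps)$ rounds, the law of the
image of any unit vector is within $\eps$ of the uniform law on the sphere,
while a number of rounds of order $\log(1/\eps)$ is necessary. For $r$ vectors
transformed together, the number of rounds is polynomial in $r\log(1/\eps)$.
The proof rests on a contraction estimate and on a spectral gap on the whole
orthogonal group, which we also show to be uniform in the dimension.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the convergence to equilibrium of the random walk on the
orthogonal group $O(n)$ defined by
\begin{equation}\label{walk}
R_k=HD_k\,HD_{k-1}\cdots HD_1 .
\end{equation}
Here $n=2^m$ with $m\geq4$, the coordinates of $\rr^n$ are indexed by
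$\ff_2^m$, the Walsh--Hadamard matrix $H$ has entries
\[
H_{aa'}=n^{-1/2}(-1)^{a\cdot a'},
\]
and the $D_j$ are independent and uniformly distributed in the group $\DD$ of
diagonal matrices with entries $\pm1$. One round $HD_j$ uses $n$ random bits
and is applied to a vector in $O(n\log n)$ operations. For this reason $R_k$ is
the standard substitute for a Haar distributed matrix $U$ in $O(n)$. It appears
in dimension reduction \cite{AC,AL,AR}, hashing \cite{AILRS}, kernel
approximation \cite{YSCHK} and quantization \cite{BKMPV}. In \cite{CRW} the
sequence \eqref{walk} is viewed as a Markov chain, and its practical success is
attributed to fast mixing.

Most of the known guarantees concern particular statistics of $R_k$, such as
the norms of projections \cite{AL,AR,SX} or the law of one coordinate of $R_2x$,
which is nearly Gaussian for every unit vector $x$ \cite{BKMPV,ZM}. Zilca and
Mendelson \cite{ZM} asked how close the law of the whole vector $R_2x$ is to
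that of $Ux$. Their answer is negative: for the worst $x$, the Wasserstein
distance between these two laws is asymptotically at least $0.635$ as $n$ goes
to infinity.

In a fixed dimension, the theorem of Bourgain and Gamburd \cite{BG}, as extended
by Benoist and de Saxc\'e \cite{BS}, gives an exponential rate of convergence,
with no control on its dependence on $n$. Bounds which are explicit in $n$ are
available for several walks with continuous steps. Kac's walk was studied in
Wasserstein distance by Oliveira \cite{Ol} and, for a few columns of the matrix,
by Pillai, Smith and Vaikuntanathan \cite{PSV}; see also \cite{Se}. Baer and
Haah \cite{BH} obtained spectral gaps independent of the dimension for Pauli
rotations and brickwork circuits, and moments of low order of a version of
\eqref{walk} with random phases were estimated in \cite{NHKW}. The couplings of
\cite{Ol,PSV,Se} bring two nearby points closer by slightly adjusting an angle.
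This has no analogue at small scales for \eqref{walk}, whose steps take finitely
many values.

These results leave open the following question: is there a number of rounds,
independent of the dimension, after which $R_kx$ is as close as desired to $Ux$
in law, and how large is it? We show that such a number exists, and we determine
it up to a power. Distances are measured by
\[
W_2(\mu,\rho)=\inf\big\{\ee|X-Y|^2\big\}^{1/2},
\]
where $X$ and $Y$ have respective laws $\mu$ and $\rho$; we also write
$W_2(X,Y)$ for the distance between the laws of $X$ and $Y$. A family of $r$
vectors is treated as a matrix $x$ in $\rr^{n\times r}$, with Frobenius norm
$|x|$. Our main result is that, for $0<\eps\leq1/2$,
\begin{equation}\label{main-intro}
W_2(R_kx,Ux)\leq\eps\,|x|\qquad\mbox{as soon as}\qquad
k\geq C\,r^{18}\log^{10}(1/\eps),
\end{equation}
with an absolute constant $C$. On the other hand, a number of rounds of order
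$r\log(1/\eps)$ is necessary for $r\leq n/2$ and small $\eps$. The exponents in
\eqref{main-intro} are not claimed to be optimal. To our knowledge, no bound
tending to $0$ with $k$ uniformly in $n$ has appeared before, even for $r=1$.

The estimate behind \eqref{main-intro} is a contraction property. If $|x|=1$ and
$X$ is any random point of the orbit of $x$, independent of the walk, then
\[
W_2(R_kX,Ux)\leq\frac12\,W_2(X,Ux)+12\,\delta
\]
after a number of rounds polynomial in $r\log(1/\delta)$. To prove it, we write
$X$ as a uniform point plus a displacement, and we show that the walk turns the
displacement into a noise which is almost isotropic and independent of the
point. The reason is that the point, known to precision $\delta$, carries too
little information to predict many orthogonal displacements at once.

Section \ref{sec-tools} gathers the properties of $W_2$ that we need, together
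with an algebraic lemma. In Section \ref{sec-gap} we prove that \eqref{walk} has
a spectral gap in all representations of $O(n)$, uniformly in $n$. Section
\ref{sec-contr} treats first a fixed precision, in Subsection \ref{sec-coarse},
and then the contraction at all scales, in Subsection \ref{sec-fine}. The upper
and lower bounds on the number of rounds are derived in Section
\ref{sec-rounds}. Throughout, $C$ denotes absolute constants and $C_\eta$
constants depending only on $\eta$; their values may change from line to line.


\section{Wasserstein distance and short words}\label{sec-tools}

If $X$ is a random matrix in $\rr^{n\times s}$ with law $\mu$, we let $T\mu$ and
$\bar\mu$ be the laws of $HD_1X$ and $UX$, where $D_1$ and $U$ are independent
of $X$. A law is called \emph{invariant} if $\mu=\bar\mu$. Thus $\bar\delta_x$
is the uniform law on the orbit $O(n)x$. A \emph{frame} is a matrix with
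orthonormal columns. For $s\leq n$ and a positive semidefinite $s\times s$
matrix $\Gamma$, we let $\UU_\Gamma$ be the law of $V\Gamma^{1/2}$, where $V$ is
a uniform $n\times s$ frame. By the polar decomposition,
$\bar\delta_x=\UU_{x^\top x}$. Relative entropy is denoted by
$\Ent(\cdot\,|\,\cdot)$.

The following facts are standard. We refer to \cite{Vi} for the general theory,
and in particular for the gluing and measurable selection of couplings, which
are used without further comment.

\begin{proposition}\label{prop-w2}
\
\begin{enumerate}
\item[i)] {\bf Convexity:} For random laws $\mu$ and $\rho$, we have
$W_2^2(\ee\mu,\ee\rho)\leq\ee\,W_2^2(\mu,\rho)$. Hence $W_2$ is not increased
by convolution with a given law, nor by left multiplication by an independent
random orthogonal matrix.

\item[ii)] {\bf Invariant laws:} If $\rho$ is invariant, then
$W_2(T^k\mu,\rho)$ is non-increasing in $k$, and
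$W_2(\mu,\bar\mu)\leq2\,W_2(\mu,\rho)$.

\item[iii)] {\bf Orbits:} We have
\[
W_2^2(\UU_\Gamma,\UU_{\Gamma'})\leq\sqrt s\,|\Gamma-\Gamma'|
\qquad\mbox{and}\qquad W_2(\UU_\Gamma,\UU_I)\leq|\Gamma-I|.
\]

\item[iv)] {\bf Bounded sets:} Two laws on the unit ball of $\rr^d$ satisfy
$W_2^2(\mu,\rho)\leq2\int|d\mu-d\rho|$. For $0<\delta\leq1$, any subset of this
ball contains a $\delta$-net of itself with at most $(3/\delta)^d$ points.

\item[v)] {\bf Talagrand's inequality} {\rm\cite{Ta}}{\bf:} If $\gamma$ is the
law of a matrix with independent $N(0,1/n)$ entries, then
$W_2^2(\mu,\gamma)\leq\frac2n\Ent(\mu\,|\,\gamma)$ for every $\mu$.

\item[vi)] {\bf Marton's inequality} {\rm\cite{Mar}, \cite[Chapter 8]{BLM}}{\bf:}
Let $\beta$ be the uniform law on $\DD$. For any law $\alpha$ on $\DD$, there
is a coupling $(D,D')$ of $\alpha$ and $\beta$ such that
\[
\sum_a\pp(D_{aa}\neq D'_{aa})^2\leq\frac12\Ent(\alpha\,|\,\beta).
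\]
\end{enumerate}
\end{proposition}

\noindent
Item ii) follows from i), which gives $W_2(\bar\mu,\rho)\leq W_2(\mu,\rho)$.
For iii), using the same frame $V$ on both sides bounds the distance by
$|\Gamma^{1/2}-\Gamma'^{1/2}|$. By the Powers--St{\o}rmer inequality \cite{PS},
the square of this quantity is at most the trace norm of $\Gamma-\Gamma'$, hence
at most $\sqrt s\,|\Gamma-\Gamma'|$. For $\Gamma'=I$ we use
$|\sqrt t-1|\leq|t-1|$.

\medskip

We shall compare the walk with some specially chosen products of its steps. For
$g$ in $O(n)$, let $\len(g)$ be the least number of factors needed to write $g$
as a product of elements of $\DD\cup H\DD H$. For a set of bits
$S\subset\{1,\dots,m\}$, let $H_S$ be the tensor product of the normalized
$2\times2$ Hadamard matrix on each bit in $S$ and of the identity on the other
bits. A \emph{shear on $S$} is a permutation of the coordinates of the form
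\[
(a_S,a_{S^c})\longmapsto\big(a_S+\psi(a_{S^c}),\,a_{S^c}\big),
\]
where $\psi:\ff_2^{S^c}\to\ff_2^S$ is an arbitrary map. We identify permutations
with their matrices.

\begin{lemma}\label{lem-words}
If $S$ has even cardinality, then $\len(g)\leq7$ for every $g$ in $H_S\DD H_S$,
and in particular for every shear on $S$.
\end{lemma}

\begin{proof}
On two bits, let $h$ be the $4\times4$ Walsh--Hadamard matrix and $J$ the
diagonal matrix with entries $(-1)^{a_1a_2}$. Then
\[
(hJh)_{aa'}=\frac14\sum_{c\in\ff_2^2}(-1)^{c_1c_2+c\cdot(a+a')}
=\frac12(-1)^{(a_1+a_1')(a_2+a_2')}.
\]
So $JhJhJ$ has entries $\frac12(-1)^{a_1a_2'+a_2a_1'}$, and equals $h$ composed
with the exchange of the two bits. We split $S$ into pairs, and let $J_S\in\DD$
act as $J$ on each pair and as the identity on the other bits. Since $H^2=I$,
\[
F:=J_S\,(HJ_SH)\,J_S=H_S\Sigma
\]
for a permutation matrix $\Sigma$. As $\Sigma$ normalizes $\DD$, we get
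$H_S\DD H_S=F\DD F^{-1}$, which proves the first assertion. The shear associated
with $\psi$ is $H_SDH_S$, where $D$ has diagonal entries
$(-1)^{a_S\cdot\psi(a_{S^c})}$.
\end{proof}


\section{Spectral gap on the orthogonal group}\label{sec-gap}

In this section we establish the following estimate, in which $\|\cdot\|$ is
the operator norm.

\begin{theorem}\label{thm-gap}
There is an absolute constant $\lambda<1$ such that
\[
\big\|\ee\,\pi(R_k)-\ee\,\pi(U)\big\|\leq\lambda^{k-1}
\]
for all $n=2^m\geq16$, all $k\geq1$ and all continuous unitary representations
$\pi$ of $O(n)$.
\end{theorem}

We first record what this gives in Wasserstein distance. The bound depends on
$n$, and will be used when $n$ is not too large.

\begin{corollary}\label{cor-gap}
If $x\in\rr^{n\times s}$, $0<\eta\leq1/2$ and $k\geq Cns\log(1/\eta)$, then
\[
W_2(T^k\delta_x,\bar\delta_x)\leq\eta\,|x|.
\]
\end{corollary}

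\begin{proof}
We may assume $|x|=1$. Let $\mu_0$ be $\bar\delta_x$ conditioned on the closed
ball with center $x$ and radius $\eta/2$. All balls of this radius centered on
the orbit have the same mass. So, by Proposition \ref{prop-w2} iv), the density
$f_0$ of $\mu_0$ with respect to $\bar\delta_x$ satisfies
\begin{equation}\label{warm}
f_0\leq(6/\eta)^{ns},\qquad\mbox{while}\qquad W_2(\delta_x,\mu_0)\leq\eta/2 .
\end{equation}
The density of $T^k\mu_0$ is $\ee\,\pi(R_k)f_0$, where $\pi$ is the natural
representation on $L^2(\bar\delta_x)$. By Theorem \ref{thm-gap}, it is within
$\lambda^{k-1}(6/\eta)^{ns}\leq\eta^2/8$ of $1$ in $L^2$, hence in $L^1$. We
conclude by items iv) and i) of Proposition \ref{prop-w2}.
\end{proof}

\medskip

The proof of Theorem \ref{thm-gap} uses two known results.

\begin{itemize}
\item[(A)] \cite[Theorem 1.2]{BS}. Let $b\geq5$, and let $\mathcal A$ be a finite
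symmetric set of matrices in $SO(b)$, with algebraic entries, which generates a
dense subgroup. Then there is $\lambda_0<1$ such that the average of $\pi$ over
$\mathcal A$ has norm at most $\lambda_0$, for every nontrivial irreducible
representation $\pi$ of $SO(b)$.

\item[(B)] \cite{Mas,CCL}. Let $\pi$ be a unitary representation of $SO(n)$
without nonzero invariant vectors. Let $I-Q_{ij}$ be the orthogonal projection
onto the vectors fixed by all rotations of the coordinate plane $(i,j)$. Then
$\sum_{i<j}Q_{ij}\geq\frac{n+2}4\,I$. This is the spectral gap of Kac's walk on
$SO(n)$.
\end{itemize}

We pass from $\DD$ and $H\DD H$ to larger groups by means of words of bounded
length. This method goes back to Shalom \cite{Sh} and Kassabov \cite{Ka}, and
was applied to random circuits in \cite{CHHLMT}. The use of a result like (A) on
gates of bounded size is as in \cite{BHH}.

\begin{proof}[Proof of Theorem \ref{thm-gap}]
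It is enough to consider a nontrivial irreducible $\pi$, for which
$\ee\,\pi(U)=0$. Let $P$ be the orthogonal projection onto the vectors fixed by
$\DD$. Then $\ee\,\pi(R_k)=(\pi(H)P)^k$ has norm at most $\|P\pi(H)P\|^{k-1}$. We
may assume $P\neq0$. Then $\pi$ is not the determinant, and so it has no nonzero
vector fixed by $SO(n)$.

Let $f=Pf$ be a unit eigenvector of the self-adjoint operator $P\pi(H)P$, with
eigenvalue $t$ of largest modulus, and let $\kappa=2\sqrt{1-t^2}$. We have
$\|\pi(H)f-tf\|=\kappa/2$, and $tf$ is fixed by $\DD$. Hence every element of
$H\DD H$ moves $f$ by at most $\kappa$, and
\begin{equation}\label{almost}
\|\pi(g)f-f\|\leq\kappa\,\len(g)
\end{equation}
for all $g$ of finite length. We have to bound $\kappa$ from below by a positive
absolute constant.

\medskip
{\bf Step 1.-} We write $m=m_0+2q$ with $4\leq m_0\leq7$ and $q\geq0$ even, and
split each index as $(z,u)\in\ff_2^{m_0}\times\ff_2^{2q}$. The coordinates with
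a given $u$ form a block of size $b=2^{m_0}$, and there are $p=2^{2q}$ blocks.
Let $K=SO(b)^p$ be the corresponding group of block diagonal rotations, and
$P_K$ the projection onto the vectors that it fixes.

In $\rr^b$, consider the reflections in the hyperplanes orthogonal to the vectors
$H_Se_z$, where $S\subset\{1,\dots,m_0\}$ has even cardinality. Let $\mathcal A$
be the set of products of two such reflections. It is symmetric, its elements
have rational entries, and it generates a dense subgroup of $SO(b)$ by Lemma
\ref{lem-dense} in the appendix. As $b$ takes only four values, (A) holds with an
absolute $\lambda_0$.

A block diagonal matrix with one of these reflections in each block is a product
of at most $64$ matrices, one in each group $H_S\DD H_S$, as is seen by grouping
the blocks according to $S$. By Lemma \ref{lem-words}, the elements of
$\mathcal A^p$ therefore have length at most $896$, and the average $M$ of $\pi$
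over $\mathcal A^p$ satisfies $\|f-Mf\|\leq896\,\kappa$. Each irreducible
representation of $K$ is a tensor product of representations of $SO(b)$, on
which $M$ acts as a tensor product. So $M$ has norm at most $\lambda_0$ on the
kernel of $P_K$, and
\begin{equation}\label{almostK}
\|f-P_Kf\|\leq\frac{\|f-Mf\|}{1-\lambda_0}\leq C\kappa .
\end{equation}
If $p=1$, then $P_Kf=0$ and the proof is complete. From now on $p\geq16$.

\medskip
{\bf Step 2.-} We identify $\ff_2^{2q}$ with $\mathbb K^2$, where $\mathbb K$ is
the field with $2^q$ elements, each factor being made of $q$ bits. Let
$\mathcal G$ be the group of affine maps of $\mathbb K^2$ with determinant $1$.
It acts doubly transitively. Each of its elements is a product of four
unitriangular matrices, alternately upper and lower, and of two translations
along the axes. Hence, for any family $(\sigma_z)$ in $\mathcal G$, the
permutation
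\[
\sigma:(z,u)\longmapsto(z,\sigma_zu)
\]
is a product of six shears on sets of cardinality $q$, and $\len(\sigma)\leq42$.
By \eqref{almost} and \eqref{almostK}, the vector $f_\sigma=\pi(\sigma)P_Kf$
satisfies $\|f-f_\sigma\|\leq C\kappa$. It is fixed by $\sigma K\sigma^{-1}$, so
that $\LL_\sigma f_\sigma=0$, where
\[
\LL_\sigma=\sum_{z<z'}\ \sum_uQ_{(z,\sigma_zu),(z',\sigma_{z'}u)}
\]
for some fixed ordering of $\ff_2^{m_0}$.

\medskip
{\bf Step 3.-} We now take the $\sigma_z$ independent and uniform in
$\mathcal G$. Then
\[
\LL:=\ee\,\LL_\sigma=\frac1p\sum_{e\in\mathcal E}Q_e ,
\]
where $\mathcal E$ is the set of pairs of indices with distinct values of $z$.
Let us check that $\LL\geq I$.

Take two indices $i,j$ with the same $z$, and an index $l$ with another $z$. A
rotation of the plane $(i,j)$ is the conjugate of a rotation of $(i,l)$ by a
quarter turn of $(j,l)$. Moreover, a rotation of a plane $e$ moves a vector $v$
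by at most $2\|Q_ev\|$. Hence
\[
\|Q_{ij}v\|^2\leq\big(2\|Q_{il}v\|+4\|Q_{jl}v\|\big)^2
\leq20\big(\|Q_{il}v\|^2+\|Q_{jl}v\|^2\big).
\]
We average over the $n-p\geq15\,p$ values of $l$ and sum over the pairs $\{i,j\}$.
This gives
\[
\sum_{e\notin\mathcal E}Q_e\leq\frac{40\,(p-1)}{n-p}\sum_{e\in\mathcal E}Q_e
\leq3\sum_{e\in\mathcal E}Q_e .
\]
By (B), we obtain $\LL\geq\frac n{16p}\,I\geq I$.

\medskip
{\bf Step 4.-} Fix $z<z'$ and a vector $v$, and let
$v_{uu'}=Q_{(z,u),(z',u')}v$. The corresponding part of $\LL_\sigma v$ is
$\sum_uv_{u\,\tau(u)}$, where $\tau=\sigma_{z'}\sigma_z^{-1}$ is uniform in
$\mathcal G$. By double transitivity, this sum has the same variance as if $\tau$
were a uniform permutation. By Hoeffding's formula \cite{Ho}, applied to each
component, this variance is
\[
\frac1{p-1}\sum_{u,u'}\|\tilde v_{uu'}\|^2\leq\frac1{p-1}\sum_{u,u'}\|v_{uu'}\|^2,
\]
where $(\tilde v_{uu'})$ is the orthogonal projection of $(v_{uu'})$ onto the
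arrays with zero row and column sums. The Cauchy--Schwarz inequality over the
pairs $z<z'$ then yields
\[
\ee\|\LL_\sigma v\|^2=\|\LL v\|^2+\ee\|(\LL_\sigma-\LL)v\|^2
\leq\|\LL v\|^2+b^2\langle v,\LL v\rangle .
\]
For $v=\LL^{-1}f$, the right hand side is at most $1+b^2$ by Step 3. Since
$\LL_\sigma$ is self-adjoint and vanishes on $f_\sigma$, we conclude that
\[
1=\langle f,\LL v\rangle=\ee\,\langle f-f_\sigma,\LL_\sigma v\rangle
\leq C\kappa\sqrt{1+b^2}.
\]
As $b\leq128$, this is the required lower bound on $\kappa$.
\end{proof}


\section{Contractive estimates independent of the dimension}\label{sec-contr}

We now remove the factor $n$ from Corollary \ref{cor-gap}. This is done first at
a fixed precision, where the point is to obtain a polynomial dependence on the
number of vectors. That dependence is then traded for precision.

\subsection{Fixed precision}\label{sec-coarse}

An entropy argument shows that the law of the walk is, at some time, almost
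unchanged by every short word. It is then enough to exhibit one random word of
moderate length which mixes.

\begin{proposition}\label{prop-coarse}
If $x\in\rr^{n\times s}$, $0<\eta\leq1/2$ and $k\geq C_\eta\,s^9$, then
\[
W_2(T^k\delta_x,\bar\delta_x)\leq\eta\,|x| .
\]
\end{proposition}

\begin{proof}
We assume $|x|=1$, write $\nu=\bar\delta_x$, and prove the bound with $6\eta$ in
place of $\eta$. Let $b$ be the smallest power of $4$ such that
$b\geq3s/\eta^4$. If $n<4b$, the result follows from Corollary \ref{cor-gap}. So
we assume that $p=n/b$ is at least $4$.

For a random matrix $Y$ with rows $Y_a$ and law $\mu$, let
$m_4(\mu)=\ee\sum_a|Y_a|^4$. For independent uniform signs $\eps_a$ and a fixed
matrix $y$, we have $\ee|\sum_a\eps_ay_a|^4\leq3|y|^4$. Therefore
\begin{equation}\label{m4}
m_4(T\mu)\leq3/n
\end{equation}
for every law $\mu$ on the orbit of $x$. This applies in particular to
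$\nu=T\nu$.

\medskip
{\bf Step 1.-} Let $\mu_0$ be as in \eqref{warm}, so that
$\Ent(\mu_0\,|\,\nu)\leq ns\log(6/\eta)$. Let $\mu_j=T^j\mu_0=f_j\nu$, and let
$\mu_j'=f_j'\nu$ be the average of $\mu_j$ under $\DD$. Since $f_j'$ is invariant
under $\DD$ and $\mu_{j+1}$ is the image of $\mu_j'$ by $H$,
\[
\Ent(\mu_j\,|\,\nu)-\Ent(\mu_{j+1}\,|\,\nu)=\Ent(\mu_j\,|\,\mu_j').
\]
We can thus fix $j$ in $\{1,\dots,k\}$ such that
\[
\Ent(\mu_j\,|\,\mu_j')\leq\frac{ns}k\log(6/\eta).
\]

Let $Y$ have law $\mu_j'$, and let $\alpha_Y$ be the law on $\DD$ which gives
mass $2^{-n}f_j(DY)/f_j'(Y)$ to $D$. Given $Y$, let $(D,D')$ be the coupling of
$\alpha_Y$ and $\beta$ from Proposition \ref{prop-w2} vi). By the invariance of
$\nu$, the matrices $DY$ and $D'Y$ have laws $\mu_j$ and $\mu_j'$, and
$\ee\Ent(\alpha_Y\,|\,\beta)=\Ent(\mu_j\,|\,\mu_j')$. Moreover
$m_4(\mu_j')=m_4(\mu_j)\leq3/n$. By the Cauchy--Schwarz inequality,
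\begin{align*}
W_2^2(\mu_j,\mu_j')&\leq4\,\ee\sum_a|Y_a|^2\,\pp(D_{aa}\neq D_{aa}'\,|\,Y)\\
&\leq4\Big(\frac3{2n}\Ent(\mu_j\,|\,\mu_j')\Big)^{1/2}
\leq C_\eta\Big(\frac sk\Big)^{1/2}.
\end{align*}
Now $\mu_j'$ is invariant under $\DD$, while $\mu_j$ is invariant under $H\DD H$
because $j\geq1$. By the triangle inequality, the image $g\mu_j$ of $\mu_j$ by
any $g$ of finite length satisfies
\begin{equation}\label{almostW}
W_2(g\mu_j,\mu_j)\leq C_\eta\Big(\frac sk\Big)^{1/4}\len(g).
\end{equation}

\medskip
{\bf Step 2.-} We split each index as $(z,u)$, where $z$ is made of a set $S$ of
$\log_2b$ bits. The cardinality of $S$ is even, and we have $p$ blocks of size
$b$, indexed by $u$. We define a random orthogonal matrix $\Theta$ in two stages.

We first apply the permutation $(z,u)\mapsto(z,u+\psi(z))$, where the $\psi(z)$
are independent and uniform. As $u$ has at least two bits, these bits are covered
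by two sets of even cardinality. So this permutation is a product of two shears
to which Lemma \ref{lem-words} applies.

We then apply $\ell$ independent factors $H_SDH_SD'$, with $D$ and $D'$
independent and uniform in $\DD$. In the $p$ blocks, they act as independent
copies of the walk \eqref{walk} in dimension $b$, run for $2\ell$ rounds. We
choose $\ell\leq C_\eta s^2$ so that Corollary \ref{cor-gap} applies to this
walk. Altogether
\begin{equation}\label{lenTheta}
\len(\Theta)\leq14+8\ell\leq C_\eta\,s^2 .
\end{equation}

\medskip
{\bf Step 3.-} Let $\Gamma=x^\top x$, and let $\rho$ be the law of the matrix
whose $p$ blocks are independent, with law $\UU_{\Gamma/p}$ on $\rr^{b\times s}$.
Let $Y$ be a random point of the orbit of $x$, independent of $\Theta$, whose law
satisfies $m_4\leq3/n$. We claim that
\begin{equation}\label{claim}
W_2(\Theta Y,\rho)\leq2\eta .
\end{equation}
We compare mixtures of uniform laws on orbits term by term, by convexity, as is
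done for spheres in \cite[Section 2]{BC}.

Let $Y^u$ be the blocks of $Y$ after the permutation, and
$\Gamma_u=(Y^u)^\top Y^u$. Let $\rho'$ be the expectation of the product of the
laws $\UU_{\Gamma_u}$. By Corollary \ref{cor-gap} in each block,
\[
W_2^2(\Theta Y,\rho')\leq\eta^2\,\ee\sum_u|Y^u|^2=\eta^2 .
\]
Given $Y$, the matrix $\Gamma_u$ is the sum over $z$ of the independent matrices
$Y_a^\top Y_a$, with $a=(z,u+\psi(z))$. Its mean is $\Gamma/p$, and its variance
is at most $\frac1p\sum_a|Y_a|^4$. So Proposition \ref{prop-w2} iii) gives
\[
W_2^2(\rho',\rho)\leq\sqrt s\,\sum_u\ee\,|\Gamma_u-\Gamma/p|
\leq p\,\sqrt{\frac{3s}{pn}}=\sqrt{\frac{3s}b}\leq\eta^2,
\]
which proves \eqref{claim}.

By \eqref{m4}, we may apply \eqref{claim} both to $\mu_j$ and to $\nu$, and the
latter is unchanged by $\Theta$. Hence $W_2(\Theta Y,\nu)\leq4\eta$ when $Y$ has
law $\mu_j$. With \eqref{almostW}, \eqref{lenTheta} and convexity, we get
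\[
W_2(\mu_k,\nu)\leq W_2(\mu_j,\nu)\leq C_\eta\Big(\frac sk\Big)^{1/4}s^2+4\eta
\leq5\eta
\]
for $k\geq C_\eta s^9$. Finally $W_2(T^k\delta_x,\mu_k)\leq\eta/2$ by
\eqref{warm}.
\end{proof}

\subsection{Arbitrary precision}\label{sec-fine}

In this subsection we fix $r\geq1$ and $0<\delta\leq1/2$, and we let
\begin{equation}\label{param}
\eta=\frac1{16},\qquad L=\log\frac3\delta,\qquad
N=\Big\lceil\frac{2rL}{\eta^2}\Big\rceil,\qquad s=Nr .
\end{equation}
Note that $L\geq1$ and $s\leq Cr^2L$.

\begin{theorem}\label{thm-contr}
Let $x\in\rr^{n\times r}$ with $|x|=1$, and let $\mu$ be any law on the orbit of
$x$. Then
\[
W_2(T^k\mu,\bar\delta_x)\leq\frac12\,W_2(\mu,\bar\delta_x)+12\,\delta
\]
for all $k\geq Cr^{18}L^9$.
\end{theorem}

The main step is the case of a displacement with a fixed shape. For $r\times r$
matrices $A$ and $B$, let $\rho_{A,B}$ be the law of $V'A+GB$, where $V'$ is a
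uniform $n\times r$ frame and $G$ is an independent $n\times r$ matrix with
independent $N(0,1/n)$ entries. This law is invariant.

\begin{lemma}\label{lem-key}
Assume $n\geq4s^2/\eta^2$. Let $V$ and $Z$ be random $n\times r$ frames with
$V^\top Z=0$, such that $V$ has a density bounded by ${\rm e}^{4r^2L}$ with
respect to the uniform law. If $A$ and $B$ are deterministic, $|A|\leq1$ and
$k\geq Cs^9$, then
\[
W_2\big(R_k(VA+ZB),\,\rho_{A,B}\big)\leq4\eta\,|B|+3\delta .
\]
\end{lemma}

\begin{proof}
Since $\rho_{A,B}$ is invariant, it is enough to obtain the bound for one value
$k=k_1+k_2\leq Cs^9$.

\medskip
{\bf Step 1.-} The first $k_1$ rounds spread the conditional law of $Z$ given
$V$ over many directions. Let $f$ be the density of $V$, and consider the matrix
valued function on frames
\[
\Phi(v)=f(v)\,\ee\big[ZZ^\top\,\big|\,V=v\big],
\qquad\mbox{for which}\qquad|\Phi|\leq\sqrt r\,{\rm e}^{4r^2L}.
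\]
The formula $(\pi(g)\Phi)(v)=g\,\Phi(g^{-1}v)\,g^\top$ defines a unitary
representation of $O(n)$ on square integrable matrix valued functions. The
function associated in the same way with $(V_1,Z_1)=R_{k_1}(V,Z)$ is
$\ee\,\pi(R_{k_1})\Phi$. Since $U(V,Z)$ is a uniform $n\times2r$ frame,
\[
(\ee\,\pi(U)\Phi)(v)=\frac r{n-r}\,(I-vv^\top).
\]
We choose $k_1\leq Cr^2L$ such that
$\lambda^{k_1-1}\sqrt r\,{\rm e}^{4r^2L}\leq\frac12\min(\eta^2/s,\delta^2)$. By
Theorem \ref{thm-gap}, the matrix $M=\ee[Z_1Z_1^\top\,|\,V_1]$ satisfies
\begin{equation}\label{spread}
\ee\|M\|\leq\frac r{n-r}+\frac{\eta^2}{2s}\leq\frac{\eta^2}s .
\end{equation}
The same theorem, applied to $f$, shows that the density of $V_1$ is within
$\delta^2/2$ of $1$ in $L^1$. So, by Proposition \ref{prop-w2} iv),
\begin{equation}\label{base}
W_2(V_1A,V'A)\leq\delta .
\end{equation}

\medskip
{\bf Step 2.-} Given $V_1$, let $Z^1,\dots,Z^N$ be independent, each with the
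conditional law of $Z_1$. We form the $n\times s$ matrix $\bZ=(Z^1,\dots,Z^N)$.
Since $M$ is positive semidefinite with trace $r$, \eqref{spread} gives
\[
\ee\,|\bZ^\top\bZ-I|^2=N(N-1)\,\ee\tr M^2\leq N^2r\,\ee\|M\|\leq\eta^2N .
\]
An $n\times s$ matrix $\bG$ with independent $N(0,1/n)$ entries satisfies
\[
\ee\,|\bG^\top\bG-I|^2=\frac{s(s+1)}n\leq\eta^2 .
\]
The laws of $U\bZ$ and $\bG$ are $\ee\,\UU_{\bZ^\top\bZ}$ and
$\ee\,\UU_{\bG^\top\bG}$. By Proposition \ref{prop-w2} iii), both are within
$\eta\sqrt N$ of $\UU_I$.

Let $\bB$ be the block diagonal matrix made of $N$ copies of $B$. Then
$\|\bB\|\leq|B|$ and $|\bZ\bB|=\sqrt N\,|B|$. Let $R$ be a copy of $R_{k_2}$
independent of $(V_1,\bZ)$, where $k_2\leq Cs^9$ is given by Proposition
\ref{prop-coarse}. Applying that proposition conditionally on $\bZ$, we obtain
\[
W_2(R\bZ\bB,\bG\bB)\leq W_2(R\bZ\bB,U\bZ\bB)+|B|\,W_2(U\bZ,\bG)
\leq3\eta\sqrt N\,|B| .
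\]
We can therefore construct $\bG$ on the same probability space as $(V_1,\bZ,R)$
in such a way that
\begin{equation}\label{coupleG}
\ee\,|R\bZ\bB-\bG\bB|^2\leq9\eta^2N\,|B|^2 .
\end{equation}

\medskip
{\bf Step 3.-} Take a $\delta$-net of the unit ball of $\rr^{n\times r}$ with at
most ${\rm e}^{nrL}$ points, and let $\Xi$ be a point of this net nearest to
$RV_1A$. If $\gamma$ is the law of $\bG$ and $\gamma_\Xi$ its conditional law
given $\Xi$, then $\ee\Ent(\gamma_\Xi\,|\,\gamma)$ is the mutual information of
$\bG$ and $\Xi$, which is at most $nrL$. We apply Talagrand's inequality for each
value of $\Xi$. This gives a matrix $\tilde\bG=(\tilde G^1,\dots,\tilde G^N)$,
with law $\gamma$ and \emph{independent of} $\Xi$, such that
\[
\ee\,|\bG-\tilde\bG|^2\leq2rL\leq\eta^2N .
\]
Together with \eqref{coupleG}, this shows that
\[
\sum_{i=1}^N\ee\,|RZ^iB-\tilde G^iB|^2\leq16\eta^2N\,|B|^2 .
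\]
We fix an index $i$ for which the corresponding term is at most $16\eta^2|B|^2$.

The matrix $R(V_1A+Z^iB)$ has the law of $R_{k_1+k_2}(VA+ZB)$, and it is within
$\delta+4\eta|B|$ of $\Xi+\tilde G^iB$ in $L^2$. Moreover
$W_2(\Xi,V'A)\leq\delta+W_2(RV_1A,V'A)\leq2\delta$ by \eqref{base}. Since $\Xi$
and $\tilde G^i$ are independent, Proposition \ref{prop-w2} i) gives
$W_2(\Xi+\tilde G^iB,\rho_{A,B})\leq2\delta$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-contr}]
If $n<4s^2/\eta^2$, then $nrL\leq Cs^3$. In this case Corollary \ref{cor-gap} and
convexity give $W_2(T^k\mu,\bar\delta_x)\leq\delta$. So we assume
$n\geq4s^2/\eta^2$, and let $w=W_2(\mu,\bar\delta_x)$.

Let $(X,Y)$ be an optimal coupling of $\mu$ and $\bar\delta_x$, with
$Y=V(x^\top x)^{1/2}$ for a uniform frame $V$. We let $A=V^\top X$. By the
Gram--Schmidt procedure, completed if necessary with coordinate vectors, we write
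\[
X-VA=(I-VV^\top)(X-Y)=ZB,
\]
where $Z$ is an $n\times r$ frame such that $V^\top Z=0$. Then $|A|^2+|B|^2=1$
and $\ee|B|^2\leq w^2$.

Take a $\delta$-net of the unit sphere of $\rr^{2r^2}$ with at most
${\rm e}^{2r^2L}$ points. Let $(A',B')$ be a point of this net nearest to
$(A,B)$, and let $X'=VA'+ZB'$, so that $|X-X'|\leq\delta$. We condition on the
value of $(A',B')$, and distinguish two cases.
\begin{itemize}
\item If this value has probability at least ${\rm e}^{-4r^2L}$, then the
conditional density of $V$ is at most ${\rm e}^{4r^2L}$, and Lemma \ref{lem-key}
applies.
\item The other values have total probability at most
${\rm e}^{-2r^2L}\leq\delta^2/9$. For them, the conditional law of $R_kX'$ is
within $2$ of $\rho_{A',B'}$, since both laws have second moment $1$.
\end{itemize}
The law $\rho=\ee\,\rho_{A',B'}$ is invariant. By convexity and Minkowski's
inequality,
\[
W_2(T^k\mu,\rho)\leq\delta+W_2(R_kX',\rho)
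\leq\delta+4\eta\,(w+\delta)+3\delta+\frac{2\delta}3\leq\frac w4+6\delta .
\]
Since $\overline{T^k\mu}=\bar\delta_x$, we conclude by Proposition
\ref{prop-w2} ii).
\end{proof}


\section{The number of rounds}\label{sec-rounds}

We can now answer the question raised in the introduction.

\begin{theorem}\label{thm-main}
There is an absolute constant $C$ such that, for all $n=2^m\geq16$, $r\geq1$,
$x\in\rr^{n\times r}$ and $0<\eps\leq1/2$,
\[
W_2(R_kx,Ux)\leq\eps\,|x|\qquad\mbox{for all}\qquad
k\geq C\,r^{18}\log^{10}(1/\eps).
\]
\end{theorem}

\begin{proof}
We may assume $|x|=1$, so that the initial distance is at most $2$. We apply
Theorem \ref{thm-contr} $j$ times in succession, with $\delta=\eps/48$ and
$j=\lceil\log_2(4/\eps)\rceil$. This takes at most $Cr^{18}\log^{10}(1/\eps)$
rounds, after which the distance is at most $2^{1-j}+24\,\delta\leq\eps$. Further
rounds do not increase it.
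\end{proof}

In the other direction, counting the values of $R_k$ gives the following bound.

\begin{proposition}\label{prop-lower}
If $x$ is an $n\times r$ frame with $r\leq n/2$, then for all $k\geq0$
\[
W_2(R_kx,Ux)\geq2^{-4k/r-2}\,|x| .
\]
\end{proposition}

\begin{proof}
Let $t=2^{-4k/r-1}$. A ball of radius $t$ covers at most a fraction $t^d$ of a
unit sphere of dimension $d$, since the surface area of convex bodies is monotone
under inclusion. Given the previous columns, each column of $Ux$ is uniform on a
unit sphere of dimension at least $n/2$. If $|Ux-y|^2\leq t^2r/2$ for a fixed
matrix $y$, then at least $r/2$ columns of $Ux$ are within $t$ of those of $y$.
So this event has probability at most $2^rt^{nr/4}$.

Now $R_kx$ takes at most $2^{nk}$ values, and
$2^{nk+r}t^{nr/4}=2^{r(1-n/4)}\leq1/2$. Thus, in any coupling,
$|R_kx-Ux|^2>t^2r/2$ with probability at least $1/2$. The result follows since
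$|x|^2=r$.
\end{proof}

\begin{remark}
\
\begin{enumerate}
\item Theorem \ref{thm-main} controls all Lipschitz statistics of the transformed
vectors at once. For instance, let $x$ be a unit vector and $\mathcal C$ an
arbitrary codebook in $\rr^n$. After $C\log^{10}(1/\eps)$ rounds, the root mean
square distance from $R_kx$ to $\mathcal C$ differs by at most $\eps$ from that of
$Ux$. No product structure is required of $\mathcal C$.

\item For fixed $r$ and $\eps$, the transform costs $O(n\log n)$ operations. Any
precision which is a fixed negative power of $n$ is reached with
$O(n\log^{11}n)$ operations.

\item Applied to the tensor powers of the standard representation, Theorem
\ref{thm-gap} gives
$\|\ee R_k^{\otimes t}-\ee\,U^{\otimes t}\|\leq\lambda^{k-1}$ for moments of every
order $t$, with no restriction relating $t$ and $n$.

\item Some lower bound on $n$ is needed, since $H$ and $\DD$ generate a finite
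group for $n=2$ and $n=4$. The tensor structure of $H$ is used in an essential
way, and we make no claim about other Hadamard matrices.

\item We do not know whether the order $r\log(1/\eps)$ given by Proposition
\ref{prop-lower} is also sufficient.
\end{enumerate}
\end{remark}


\section*{Appendix: Density of the group generated in one block}

We prove here the lemma used in Step 1 of the proof of Theorem \ref{thm-gap}. It
is an instance of the theorem of Eaton and Perlman \cite{EP} on infinite
irreducible reflection groups. We write $\tau_w$ for the reflection in the
hyperplane orthogonal to $w$.

\begin{lemma}\label{lem-dense}
Let $b=2^{m_0}$ with $m_0\geq4$, and let $\mathcal W$ be the set of the vectors
$H_Se_z$ in $\rr^b$, where $S$ has even cardinality. Then the products
$\tau_w\tau_{w'}$, with $w$ and $w'$ in $\mathcal W$, generate a dense subgroup
of $SO(b)$.
\end{lemma}

\begin{proof}
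Let $\mathcal O$ be the closure of the group generated by the $\tau_w$. The words
of even length are exactly those which lie in the open subgroup $SO(b)$, so it
is enough to show that $\mathcal O$ contains $SO(b)$. For a subspace $E$ of
$\rr^b$, we let $SO(E)$ act trivially on $E^\perp$.

The set $\mathcal W$ contains the basis vectors, which correspond to
$S=\emptyset$. If $S$ has four elements, the angle $\theta$ between $e_0$ and
$H_Se_0$ satisfies $2\cos\theta=1/2$. This is not an algebraic integer, so
$\theta/\pi$ is irrational, and $\mathcal O$ contains all rotations of the plane
spanned by these two vectors. Let $E$ be a subspace of maximal dimension such
that $SO(E)\subset\mathcal O$. Then $\dim E\geq2$. We assume that $E\neq\rr^b$
and derive a contradiction.

Join two elements of $\mathcal W$ when they are not orthogonal. The resulting
graph is connected, because $H_Se_z$ is joined to $e_{z'}$ whenever $z$ and $z'$
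agree outside $S$. As $\mathcal W$ spans $\rr^b$, it must therefore contain a
vector $w$ which belongs neither to $E$ nor to $E^\perp$. Then $E$ and $\tau_wE$
are distinct hyperplanes of $E'=E+\rr w$.

The Lie algebra of $\mathcal O\cap SO(E')$ contains both $\mathfrak{so}(E)$ and
$\mathfrak{so}(\tau_wE)$, which are distinct, and it is stable under conjugation
by $SO(E)$. But $\mathfrak{so}(E')/\mathfrak{so}(E)$ is isomorphic to $E$, which
is an irreducible real representation of $SO(E)$. So this Lie algebra is all of
$\mathfrak{so}(E')$, and $SO(E')\subset\mathcal O$. This contradicts the choice
of $E$.
\end{proof}


\end{document}
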